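\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
{\LARGE Blow-up of Normalized Solutions to Nonlinear Dirac Equations for Every Power}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract}: {\small We study the Cauchy problem for the nonlinear Dirac equation with prescribed charge
\[
\begin{cases}
i\partial_t\psi=-ic\sum\limits_{k=1}^d\alpha_k\partial_k\psi+mc^2\beta\psi-|\psi|^{s-2}\psi,\\[2pt]
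\displaystyle\int_{\R^d}|\psi|^2dx=1,
\end{cases}
\]
in dimension $d\ge2$. For every power $s>2$, every speed of light $c>0$ and every mass $m\ge 0$, we construct smooth compactly supported data that blow up in finite time. Such data are dense among the normalized functions of the energy space. In the mass-subcritical range $2<s<2+2/d$ they are dense in every Sobolev norm, and arbitrarily small smooth data can blow up. Consequently, normalized ground states are unstable by blow-up for every finite $c$, although their nonrelativistic limits are orbitally stable. The singularity is produced by a cascade of thin layers around a light ray, each of which amplifies the next.}

\medskip
\noindent{\bf AMS} Subject Classification: 35Q41, 35B44, 35B35.

\section{Introduction}

This paper concerns the evolution equation
\begin{equation}\tag{NDE}\label{NDE}
i\partial_t\psi=-ic\sum_{k=1}^d\alpha_k\partial_k\psi+mc^2\beta\psi-|\psi|^{s-2}\psi,\qquad x\in\R^d .
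\end{equation}
Here $\psi$ is a spinor field and $\alpha_1,\dots,\alpha_d,\beta$ are anticommuting Hermitian matrices whose squares are the identity. In the physical case $d=3$, the field takes values in $\C^4$ and
\[
\alpha_k=\begin{pmatrix}0&\sigma_k\\ \sigma_k&0\end{pmatrix},\qquad
\beta=\begin{pmatrix}I&0\\0&-I\end{pmatrix},
\]
with the Pauli matrices $\sigma_k$. The charge $\|\psi(t)\|_{L^2}^2$ is conserved, and a function of charge one is called \emph{normalized}. We ask whether smooth normalized data remain regular for all time.

\subsection{Motivations}

Chen, Ding, Guo and Wang \cite{CDGW} constructed normalized standing waves $e^{-i\omega t}u(x)$ for large $c$. They treated three-dimensional Dirac equations with decaying potentials, a Hartree term and a power $s\in(2,8/3]$, and proved convergence to Schr\"odinger ground states as $c\to\infty$. For \eqref{NDE} itself, normalized ground states were obtained by Coti Zelati and Nolasco \cite{CN} for $s\le 8/3$. Chen, Ding and Guo \cite{CDG} proved their existence and nonrelativistic limit for all $s<3$. See \cite{CGZ,WC} for recent developments.

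A main reason to prescribe the charge is dynamical. The limiting Schr\"odinger equation in $\R^3$ is globally well posed in $H^1$ for $s<10/3$, and its normalized ground states are orbitally stable by the theorem of Cazenave and Lions \cite{CL}. One would like to know whether these properties survive for large finite $c$. The Dirac energy is strongly indefinite and gives no a priori bound. However, the charge is subcritical for the scaling of the equation when $s<2+2/d$, so one might still expect global regularity in that range.

For $d=1$, integration along characteristics bounds $|\psi|$ for every $s$; this argument goes back to Delgado \cite{De}. Huh and Pelinovsky \cite{HP} excluded a class of self-similar singularities for more general one-dimensional models. For $d\ge2$, the cubic equations have a local theory \cite{EV} and a global theory for small data \cite{BH,BC}. Global solutions are also known for special classes of large data \cite{CHN,DLZ}. We refer to \cite{HMM} for a recent account. The blow-up theorems of D'Ancona and Okamoto \cite{DO} concern nonlinearities that destroy the conservation of charge. We know of no earlier result deciding global regularity for \eqref{NDE} in the mass-subcritical range when $d\ge 2$.

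\subsection{Main Results}

A \emph{regular solution} on $[0,T]$ is a distributional solution $\psi\in C([0,T],L^2)$ such that
$\int_0^T\|\psi(t)\|_{L^\infty}^{s-2}dt<\infty$. This class contains all bounded solutions of finite charge.

\begin{definition}\label{def}
A function $\psi^0\in C_c^\infty(\R^d)$ is a \emph{blow-up datum with time $T$} if, for some $x_*\in\R^d$, equation \eqref{NDE} has a nowhere vanishing $C^\infty$ solution $\psi$ in the cone
\[
\{0\le t<T,\ |x-x_*|\le c(T-t)\}
\]
which equals $\psi^0$ on the base of the cone and satisfies
\[
\int_0^T\max_{|x-x_*|\le c(T-t)}|\psi(t,x)|^{s-2}\,dt=\infty .
\]
\end{definition}

Such a datum has no regular solution on $[0,T]$, see Lemma \ref{unique}. Since $\psi$ does not vanish, the singularity is unrelated to the limited smoothness of $|\psi|^{s-2}\psi$ at zero. Our first theorem shows that no power is small enough to prevent blow-up.

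\begin{theorem}\label{thm1}
Let $d\ge2$, $s>2$, $c>0$, $m\ge0$ and $0\le\sigma<(d+1)/4$. For every normalized $u\in H^\sigma(\R^d)$ and every $\eps>0$, there is a normalized blow-up datum $\psi^0$ with time $T<\eps$ such that $\|\psi^0-u\|_{H^\sigma}<\eps$.
\end{theorem}

The range of $\sigma$ always includes the energy space $H^{1/2}$. Below the mass-critical power, the restriction on $\sigma$ disappears if the time is allowed to be long.

\begin{theorem}\label{thm2}
Let $d\ge2$, $2<s<2+2/d$, $c>0$, $m\ge0$ and $k\in\mathbb N$. There are blow-up data of arbitrarily small $H^k$ norm. Moreover, every normalized $u\in H^k(\R^d)$ is a limit in $H^k$ of normalized blow-up data.
\end{theorem}

Taking for $u$ the profile of a standing wave, we obtain the following statement. It applies in particular to the ground states of \cite{CDG,CN}.

\begin{corollary}
Let $d=3$, $c>0$ and $s>2$. Every normalized standing wave of \eqref{NDE} with profile in $H^k$, $k\ge1$, is unstable by blow-up under normalized perturbations that are arbitrarily small in $H^{1/2}$. If $s<8/3$, the perturbations can be taken arbitrarily small in $H^k$.
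\end{corollary}

The instability does not use the structure of the standing wave: the perturbation blows up by itself. As noted above, the assumption $d\ge2$ is necessary. For $d=3$ and $s\le4$, the usual Strichartz argument (compare \cite{EV}) bounds the lifespan from below on bounded subsets of $H^\sigma$, $\sigma>1$. In that case the range $\sigma<1$ in Theorem \ref{thm1} is optimal up to the endpoint. This local theory is not used in the proofs.

Let us describe the mechanism. In a very thin layer behind a null plane, \eqref{NDE} reduces to a forced anharmonic oscillator along each light ray. A slightly tilted ray crosses the layer slowly and meets a different oscillator at each time. By choosing the profile of the layer, we can therefore prescribe the phase of the solution along the tilted ray. A suitable phase drives an exponentially small perturbation up to a fixed large multiple of the background amplitude. We put this perturbation in a second, much thinner layer, and repeat. The amplification is so strong that the initial perturbations are summable in $C^\infty$.

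The strategy of layers that amplify one another is due to C\'ordoba and Mart\'inez-Zoroa \cite{CM} in fluid mechanics; see also Zheng \cite{Zh}. The reduction of thin fronts and pulses to equations along rays is classical \cite{RR,CR}, and concentration along a light ray appears in the counterexamples of Lindblad \cite{Li}. Our choice of phase is a form of autoresonance \cite{FF}.

Section 2 reduces the problem to a planar system and introduces the equation along a ray. Section 3 shows how to insert one layer into an exact solution. Section 4 constructs the cascade and proves both theorems. The starting solution for Theorem \ref{thm2} is constructed in the Appendix.

\medskip
\noindent\textbf{Notations.}
\begin{itemize}
\item $q=s-2$, $\lambda=q/2$ and $\vartheta=\min\{q,1\}$;
\item a dot denotes $d/dt$, and $\Re$ the real part;
\item $\|\cdot\|$ applied to a matrix is the Euclidean operator norm;
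\item $C$ is a positive constant whose value may vary; its dependence is specified in each section.
\end{itemize}

\section{Preliminary Results}

Replacing $\psi(t,x)$ by $c^{-1/q}\psi(t/c,x)$ and $m$ by $mc$, we take $c=1$ in all constructions. The charge will be adjusted at the very end.

\begin{lemma}\label{unique}
A blow-up datum with time $T$ has no regular solution on $[0,T]$.
\end{lemma}

\begin{proof}
Let $\tilde\psi$ be a regular solution and let $\psi$ be as in Definition \ref{def}. Write $B_t=\{|x-x_*|\le T-t\}$. The local $L^2$ estimate for the linear Dirac equation gives
\[
\|(\psi-\tilde\psi)(t)\|_{L^2(B_t)}\le C\int_0^t\big(\|\psi\|^q_{L^\infty(B_{t'})}+\|\tilde\psi\|^q_{L^\infty}\big)\|\psi-\tilde\psi\|_{L^2(B_{t'})}\,dt' .
\]
By Gronwall's inequality $\psi=\tilde\psi$ in the cone. This contradicts the integrability of $\|\tilde\psi\|_{L^\infty}^q$.
\end{proof}

We use solutions that depend only on $(t,x_1,x_2)$. The matrices $\alpha_1$ and $i\alpha_2\beta$ commute. Choose a common unit eigenvector $e_1$ with $\alpha_1e_1=e_1$, and put $e_2=\alpha_2e_1$. For $\psi=ve_1+we_2$, equation \eqref{NDE} becomes
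\begin{equation}\label{planar}
\begin{cases}
(\partial_t+\partial_1)v+\partial_2w=F(v,w)-mw,\\
(\partial_t-\partial_1)w+\partial_2v=F(w,v)+mv,
\end{cases}
\qquad F(v,w)=iN^{q/2}v,\quad N=|v|^2+|w|^2,
\end{equation}
up to the sign of $m$. We therefore allow $m\in\R$, and write $\psi=(v,w)$. System \eqref{planar} is invariant under translations. It is also invariant under a rotation of $x$ by an angle $\theta$ combined with the real rotation of $(v,w)$ by $\theta/2$.

Fix $0<T\le1$. A \emph{ray} is an affine map $\gamma:[0,T]\to\R^2$ of unit speed. By the above symmetries there are \emph{adapted coordinates} in which $\gamma(t)=(t,0)$. The components $(U(t),W(t))$ of $\psi(t,\gamma(t))$ in these coordinates are called the \emph{trace} of $\psi$ on $\gamma$.

For holomorphic extensions we identify $\C^2$ with $\R^4$ and regard the factor $i$ in $F$ as a real matrix. Extensions take values in $\R^4\otimes\C$, and $N$ is extended as a polynomial. If $X\in\R^4$ and $|X|\ge1/2$, then $F$ is holomorphic and bounded by $C|X|^{1+q}$ in the complex ball of radius $1/8$ about $X$.

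\begin{definition}
Let $\psi\in C^\infty([0,T]\times\R^2,\C^2)$ and let $\gamma$ be a ray. The pair $(\psi,\gamma)$ is \emph{$\Lambda$-regular} if $\psi$ solves \eqref{planar} in
\[
\cK(\gamma,\Lambda)=\{0\le t\le T,\ |x-\gamma(T)|\le T-t+\Lambda^{-1}\},
\]
and $\psi$ extends holomorphically, with bound $\Lambda$, to the $\Lambda^{-1}$-neighborhood in $\C^3$ of the segment $\{(t,\gamma(t)):0\le t\le T\}$.
\end{definition}

This property persists when $\Lambda$ is increased. To a trace $(U,W)$ we associate the \emph{ray equation}
\begin{equation}\label{ray}
\dot Z=F(U+Z,W)-F(U,W).
\end{equation}
Its solutions exist on all of $[0,T]$. Indeed, $v=U+Z$ satisfies $\dot v=F(v,W)+\dot U-F(U,W)$, and $\Re(\bar vF(v,W))=0$. We have
\begin{equation}\label{DF}
D_vF(v,w)z=iN^{q/2}z+iqN^{q/2-1}\Re(\bar vz)v .
\end{equation}
The \emph{propagator along} a curve $(v(t),w(t))$ is the solution operator $\cR(t,t')$ of $\dot z=D_vF(v,w)z$. By \eqref{DF}, $|\Re(\bar z\,D_vF z)|\le\lambda N^{q/2}|z|^2$, so that
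\begin{equation}\label{univ}
\|\cR(t,t')\|\le\exp\Big|\lambda\int_{t'}^tN^{q/2}\Big| .
\end{equation}
Since $F$ is smooth away from zero and homogeneous of degree $1+q$,
\begin{equation}\label{holder}
\|DF(X)-DF(Y)\|\le CB^{q-\vartheta}|X-Y|^\vartheta\qquad\text{for }|X|,|Y|\le B .
\end{equation}

Let $E$ be a positive function on an interval containing $a$. A propagator is \emph{$(\Gamma,E,a)$-bounded} if
\[
\|\cR(t,t')\|\le\Gamma E(t)/E(t')\quad\text{whenever $t'$ lies between $a$ and $t$.}
\]

\begin{lemma}\label{pert}
Let $\cR$ and $\tilde\cR$ be the solution operators of $\dot z=\mathcal Mz$ and $\dot z=\tilde{\mathcal M}z$. Suppose that $\cR$ is $(\Gamma,E,a)$-bounded and $\int\|\tilde{\mathcal M}-\mathcal M\|\le\eta\le1/(2\Gamma)$. Then $\tilde\cR$ is $(2\Gamma,E,a)$-bounded, and $\tilde\cR-\cR$ is $(2\Gamma^2\eta,E,a)$-bounded.
\end{lemma}

\begin{proof}
Duhamel's formula and Gronwall's inequality give $\|\tilde\cR(t,t')\|E(t')/E(t)\le\Gamma e^{\Gamma\eta}\le 2\Gamma$. Inserting this bound in Duhamel's formula gives the second claim.
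\end{proof}

The difference of two solutions of \eqref{ray} satisfies a linear equation whose matrix is the average of $D_vF$ over the segment joining them. Together with a continuity argument, Lemma \ref{pert} therefore also compares nearby solutions of \eqref{ray}.

\section{The insertion of a thin layer}

The next proposition realizes a one-parameter family of solutions of \eqref{ray} inside an exact solution of \eqref{planar}. In this section constants depend only on $q$.

\begin{proposition}\label{layer}
There are $M_0,\Lambda_*\ge1$, depending only on $q$, such that the following holds for $M\ge8M_0$ and $\Lambda\ge\max\{\Lambda_*,|m|\}$.

Let $(\psi,\gamma)$ be $\Lambda$-regular, with trace $(U,W)$ satisfying $|W|\ge1/2$. Let $a\in[0,T]$ and let $E:[0,T]\to(0,1]$ be continuous. Let $g\in C^2(\R,\C)$ vanish on $(-\infty,1]$ and satisfy $\|g\|_{C^2}\le\Lambda E(a)$. Denote by $Z(\cdot,\zeta)$ the solution of \eqref{ray} with $Z(a,\zeta)=g(\zeta)$. Assume that the propagator along $(U+Z(\cdot,\zeta),W)$ is $(\Lambda,E,a)$-bounded for every $\zeta\in\R$.

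Put $\delta=\Lambda^{-M}$. In coordinates adapted to $\gamma$, define the ray
\[
\gamma_+(t)=\big(t-\delta(1+t),\,t\sin\theta\big),\qquad \theta=\arccos(1-\delta).
\]
Then $\cK(\gamma_+,\delta^{-2})\subset\cK(\gamma,\Lambda)$, and there is $\varphi$ such that $(\psi+\varphi,\gamma_+)$ is $\delta^{-2}$-regular and:
\begin{itemize}
\item[(i)] the trace of $\psi+\varphi$ on $\gamma_+$ differs from $\big(U(t)+Z(t,1+t),W(t)\big)$ by at most $\Lambda^{-q-5}$ in $C^1[0,T]$;
\item[(ii)] $\varphi$ is supported in $\{0\le t-x_1\le4\delta,\ |x_2|\le6\sqrt\delta\}$, and $|\psi+\varphi|\ge1/4$ on that set;
\item[(iii)] every space-time derivative of order $k\ge 0$ satisfies
\[
|\partial^k\varphi(t,x)|\le C_k\Lambda^{M_0(k+1)}\delta^{-k}\max_{|t'-t|\le1/\Lambda}E(t').
\]
\end{itemize}
\end{proposition}

\begin{proof}
Put $\eps=\Lambda^{-M_0}$, so that $\delta\le\eps^8$. We write $X\prec Y$ if $X\le\Lambda^CY$ with $C$ independent of $M_0$ and $M$. The number $M_0$ is chosen large compared with all these constants.

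Let $\cR_\zeta$ be the propagator in the hypothesis. Since $\partial_\zeta Z=\cR_\zeta(t,a)g'(\zeta)$, we have $|Z|+|\partial_\zeta Z|\prec E(t)$ for $0\le\zeta\le4$. Below, $F$ is only evaluated near real points with $|w|\ge1/2$ and norm $\prec1$. Its derivatives of any fixed order are $\prec1$ there.

\medskip
\textbf{Step 1: a holomorphic profile.} Let
\[
\mathcal Z=\{\zeta\in\C:0<|\zeta|<4,\ |\arg\zeta|<\eps\},\qquad e(\zeta)=e^{-1/(2|\zeta|)},
\]
and define
\[
\tilde g(\zeta)=\frac{e^{-1/\zeta}}{\sqrt\pi\,\eps}\int_1^\infty e^{-(\zeta-\zeta')^2/\eps^2}e^{1/\zeta'}g(\zeta')\,d\zeta' .
\]
For $\zeta\in\mathcal Z$, the normalized Gaussian has $L^1$ norm at most $e^{16}$. Hence, on $\mathcal Z$,
\begin{equation}\label{gt}
|\tilde g(\zeta)|\prec E(a)e(\zeta),\qquad |\tilde g(\zeta)-g(|\zeta|)|+|\tilde g'(\zeta)-g'(|\zeta|)|\prec\eps E(a).
\end{equation}

Let $\tilde Z(\cdot,\zeta)$ solve the complexified equation \eqref{ray} with $\tilde Z(a,\zeta)=\tilde g(\zeta)$, and let $\tilde\cR_\zeta$ be the propagator along $(U+\tilde Z,W)$. As long as $|\tilde Z(t,\zeta)-Z(t,|\zeta|)|\le\sqrt\eps$, Lemma \ref{pert} gives
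\begin{equation}\label{Zt}
|\tilde Z(t,\zeta)-Z(t,|\zeta|)|\le2\Lambda\frac{E(t)}{E(a)}|\tilde g(\zeta)-g(|\zeta|)|\prec\eps E(t).
\end{equation}
By continuity, $\tilde Z$ exists and \eqref{Zt} holds on $[0,T]$. The same lemma shows that $\tilde\cR_\zeta$ is $(2\Lambda,E,a)$-bounded and that $\tilde\cR_\zeta-\cR_{|\zeta|}$ is $(\Lambda^C\eps,E,a)$-bounded. Using \eqref{ray} for $\partial_t$ and $\partial_\zeta\tilde Z=\tilde\cR_\zeta(t,a)\tilde g'$ for $\partial_\zeta$, we obtain
\begin{equation}\label{C1}
\|\tilde Z-Z\|_{C^1([0,T]\times[1,2])}\prec\eps .
\end{equation}

Let $\mathcal T$ be the complex $\eps$-neighborhood of $[0,T]$. For $\tau\in\mathcal T$, let $\hat\tau$ be the nearest point of $[0,T]$ and set $E(\tau)=E(\hat\tau)$. We integrate from $a$ to $\tau$ along the broken line through $\hat\tau$, and denote its length by $\ell(\tau)\le2$. The vector field in \eqref{ray} and its derivative are $\prec1$. The local existence theorem therefore extends $\tilde Z$ and $\tilde\cR_\zeta$ holomorphically to $\tau\in\mathcal T$, and
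\begin{equation}\label{cplx}
|\tilde Z(\tau,\zeta)-Z(\hat\tau,|\zeta|)|\prec\eps,\qquad
|\tilde Z(\tau,\zeta)|\prec E(\tau)e(\zeta),\qquad
\|\tilde\cR_\zeta(\tau,\tau')\|\prec\frac{E(\tau)}{E(\tau')}
\end{equation}
for $\tau'$ on the path to $\tau$. For the factor $e(\zeta)$ we used \eqref{gt}, \eqref{Zt} and the fact that $Z(\cdot,|\zeta|)=0$ when $|\zeta|\le1$.

\medskip
\textbf{Step 2: the Goursat problem.} Use the coordinates
\[
\tau=\frac{t+x_1}2,\qquad\zeta=\frac{t-x_1}\delta,\qquad y=x_2 ,
\]
in which $\partial_t+\partial_1=\partial_\tau$ and $\partial_t-\partial_1=2\delta^{-1}\partial_\zeta$. Write $\psi=(v,w)$. The function $(v+\tilde Z+z,w+h)$ solves \eqref{planar} wherever $\psi$ does, provided that
\begin{equation}\label{fix}
z=I_1(Q_1-\partial_yh),\qquad h=\frac\delta2I_2(Q_2-\partial_yz).
\end{equation}
Here
\begin{gather*}
I_1f=\int_a^\tau\tilde\cR_\zeta(\tau,\tau')f(\tau',\zeta,y)\,d\tau',\qquad I_2f=\int_0^\zeta f(\tau,\zeta',y)\,d\zeta',\\
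\begin{aligned}
Q_1={}&F(v+\tilde Z+z,w+h)-F(v,w)-F(U+\tilde Z,W)+F(U,W)\\&-D_vF(U+\tilde Z,W)z-mh,\\
Q_2={}&F(w+h,v+\tilde Z+z)-F(w,v)+m(\tilde Z+z).
\end{aligned}
\end{gather*}

We solve \eqref{fix} in a Banach algebra of power series, in the spirit of \cite{Wa}. Let $\rho(\tau,\zeta)=\eps^2e^{-\ell(\tau)-|\zeta|}\ge e^{-6}\eps^2$. For $f=\sum_kf_k(\tau,\zeta)y^k$ with $f_k$ holomorphic on $\mathcal T\times\mathcal Z$, put
\[
\|f\|_0=\sum_k\sup\rho^k|f_k|,\qquad\|f\|_1=\sum_k\sup\frac{\rho^k|f_k|}{E(\tau)e(\zeta)} .
\]
Then $\|f\|_0\le\|f\|_1$ and $\|f\tilde f\|_j\le\|f\|_0\|\tilde f\|_j$ for $j=0,1$. Along the path of $I_1$, and along the radial path of $I_2$, the integral of $(k+1)\rho^{-k-1}$ with respect to arc length is at most the value of $\rho^{-k-1}$ at the endpoint. By \eqref{cplx} and the monotonicity of $e$ in $|\zeta|$,
\begin{equation}\label{I}
\|I_jf\|_1\prec\|f\|_1,\qquad\|I_j\partial_yf\|_1\prec\eps^{-2}\|f\|_1,\qquad j=1,2 .
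\end{equation}

Cauchy's estimates and $\Lambda$-regularity give $\|\psi-(U,W)(\tau)\|_0\prec\eps^2$, while $\|\tilde Z\|_1\prec1$. Expand $DF$ in its Taylor series about $(U+\mu\tilde Z,W)$, where $0\le\mu\le1$. This shows that the map $f\mapsto DF((U+\mu\tilde Z,W)+f)$ is bounded and Lipschitz for $\|\cdot\|_0$ on a ball of fixed small radius, with constants $\prec1$. At $z=h=0$,
\[
Q_1=\int_0^1\big[D_vF(v+\mu\tilde Z,w)-D_vF(U+\mu\tilde Z,W)\big]\tilde Z\,d\mu ,
\]
so that $\|Q_1\|_1\prec\eps^2$. In the same way $\|Q_2\|_1\prec1$ at $z=h=0$.

Consider the ball $\|z\|_1+\eps^{-4}\|h\|_1\le\eps$. On it, the Lipschitz constant of $Q_1$ for $\|\cdot\|_1$ is $\prec\eps$ in $z$ and $\prec1$ in $h$. Both Lipschitz constants of $Q_2$ are $\prec1$. We now use \eqref{I}, the bound $\delta\le\eps^8$ and the norm $\|z\|_1+\eps^{-4}\|h\|_1$. The right side of \eqref{fix} has size $\prec\eps^2$ at the origin and Lipschitz constant $\prec\eps$. It is thus a contraction of the ball. The fixed point is real at real points and satisfies
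\begin{equation}\label{small}
\|z\|_1+\|h\|_1\prec\eps^2 .
\end{equation}

\textbf{Step 3: gluing.} Choose a smooth cutoff function of $(\zeta,y/\sqrt\delta)$ that equals one for $\zeta\le3$, $|y|\le5\sqrt\delta$ and vanishes for $\zeta\ge7/2$ or $|y|\ge6\sqrt\delta$. Let $\varphi$ be its product with $(\tilde Z+z,h)$ for $\zeta>0$, and let $\varphi=0$ for $\zeta\le0$.

At a real point of the support, apply Cauchy's estimates with radii $\eps/2$, $\eps\zeta/2$ and $e^{-7}\eps^2$ in $\tau$, $\zeta$ and $y$. The factor $e(\zeta)$ absorbs all negative powers of $\zeta$. Hence $\varphi$ is smooth across $\zeta=0$ and (iii) holds. The second component of $\psi+\varphi$ differs from $W(t)$ by $\prec\eps^2$ on the set in (ii), which proves (ii).

The inclusion of the cones follows from $|\gamma_+(T)-\gamma(T)|\le2\sqrt\delta$. If $(t,x)\in\cK(\gamma_+,\delta^{-2})$ and $\zeta\ge0$, then $\zeta\le2+\delta$ and
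\[
(y-T\sin\theta)^2\le(T-t+\delta^2)^2-\max\{T-t-2\delta,0\}^2\le5\delta .
\]
Thus $|y|\le4\sqrt\delta$, and the cutoff equals one near this point. So $\psi+\varphi$ solves \eqref{planar} in $\cK(\gamma_+,\delta^{-2})$.

On the new ray we have
\[
\tau=t-\tfrac\delta2(1+t),\qquad\zeta=1+t,\qquad y=t\sin\theta .
\]
Therefore $\psi+\varphi$ extends to the complex $\delta^2$-neighborhood of this segment with a bound $\prec1$, and the new pair is $\delta^{-2}$-regular.

It remains to compare the traces in $C^1$. By \eqref{small} and Cauchy's estimates, $z$ and $h$ contribute $\prec\eps$. Replacing $\tilde Z(\tau,1+t)$ by $Z(t,1+t)$ costs $\prec\delta\eps^{-2}+\eps$, by \eqref{C1}. Replacing $\psi(t,\gamma_+(t))$ by $(U,W)(t)$ costs $\prec\sqrt\delta$, and so does the rotation of the components by $\theta/2$. The total error is $\prec\eps$, which gives (i).
\end{proof}

\section{Blow-up of the Normalized Solutions}

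Fix $M\ge8M_0$. Then fix $R\ge3$ with $R^{\vartheta^2/50}\ge4M^2$, and put $K=6^{1+q}$. From now on, constants may depend on $q$, $M$ and $R$, but not on $m$, $T$ or the amplitude $A$. To a large number $A$ we associate
\[
V=A^q,\qquad L=A^{\vartheta/10},\qquad G=L^{\vartheta/5},\qquad\Lambda=e^{\sqrt G}.
\]
Here $V$ is the nonlinear frequency. In units of $1/V$, the number $G$ will be the duration of the amplification and $L$ the time left after it. As $A\to\infty$, $\Lambda$ dominates every power of $A$, and $e^{\lambda G/2}$ dominates every power of $\Lambda$. If $A_+/A\in[R,R+1]$, the associated numbers satisfy
\begin{equation}\label{next}
4M^2G\le G_+\le CG,\qquad\Lambda_+\ge\Lambda^{2M},\qquad L_+/V_+\le L/(4V).
\end{equation}

\subsection{Free rotation and amplification}

The first lemma describes the ray equation when the forcing is weak.

\begin{lemma}\label{free}
Let $T-b=L/V$. Suppose that on $[b,T]$
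\[
\frac d{dt}(v-P)=F(v,W)+f,\qquad |P|,|W|,|f|\le K,
\]
and that $v_0=v(b)$ satisfies $|v_0|\le C_1A$ for some constant $C_1$. If $A$ is large, then $|v|\le2C_1A$, and the propagator along $(v,W)$ satisfies $\|\cR(t,t')\|\le CL$ for all $t,t'\in[b,T]$. If moreover $|v_0|\ge A$, then
\[
v(t)=v_0\,e^{i|v_0|^q(t-b)}\big(1+O(L^2/A)\big).
\]
\end{lemma}

\begin{proof}
Let $\Theta=\int_b^tN^{q/2}$, where $N=|v|^2+|W|^2$. Then
\[
\frac d{dt}\big[e^{-i\Theta}(v-P)\big]=e^{-i\Theta}\big(f+iN^{q/2}P\big).
\]
The right side is $O(V)$ as long as $|v|\le2C_1A$. By continuity, $|e^{-i\Theta}v-v_0|\le CL$ on $[b,T]$.

If $|v_0|\le\sqrt A$, then $\int_b^TN^{q/2}\le CLA^{-q/2}\le1$, and \eqref{univ} bounds the propagator. Otherwise $N^{q/2}=|v_0|^q(1+O(L/|v_0|))$, which gives the formula for $v$ when $|v_0|\ge A$. By \eqref{DF}, the matrix of the linear equation for $e^{-i\Theta}z$ is $\mathcal M_0+O(VL/\sqrt A)$, where
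\[
\mathcal M_0z=iq|v_0|^{q-2}\Re(\bar v_0z)v_0 .
\]
Since $\mathcal M_0^2=0$, we have $\|e^{(t-t')\mathcal M_0}\|\le CL$. As $L^3/\sqrt A\to0$, Lemma \ref{pert} completes the proof.
\end{proof}

Next we define the phase that produces growth. On $(-\infty,-1]$, let $X(r)>0$ and $\Phi(r)$ solve
\[
X'=\frac{n(X)-1}{\sqrt2},\qquad\Phi'=n(X)+\frac{X'}X,\qquad X(-1)=R+4,
\]
where $n(X)=(1+\sqrt2X+X^2)^{q/2}$. Since $X'=\lambda X+O(X^2)$, we have $X(r)\le Ce^{\lambda r}$. Substitution shows that $U_*=e^{i\Phi}$ and $Z_*=Xe^{i\pi/4}U_*$ satisfy
\begin{equation}\label{model}
Z_*'=F(U_*+Z_*,0)-F(U_*,0).
\end{equation}
Extend $\Phi'$ smoothly to $\R$ so that $\Phi'=1$ on $[0,\infty)$ and $\int_{-1}^0|\Phi'-1|\le1$. Fix the additive constant by $\Phi(0)=0$. Then $\Phi'$ and $\Phi''$ are bounded on $\R$. Continue $Z_*$ by \eqref{model}. For every solution $Z$ of \eqref{model}, the modulus $|U_*+Z|$ changes at a rate at most $|\Phi'-1|$. In particular,
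\begin{equation}\label{gain}
|U_*(0)+Z_*(0)|\ge R+3 .
\end{equation}
The growth rate $\lambda$ of $Z_*$ near $-\infty$ is the largest rate allowed by \eqref{univ}. This is why no error can outgrow the perturbation that we amplify.

Given times $a\le b$ and $z_0\in\C$, let $Z_\mu$ be the solution of \eqref{ray} with $Z_\mu(a)=\mu z_0$, for $0\le\mu\le1$. Let $\cR_\mu$ be the propagator along $(U+Z_\mu,W)$, and set
\[
p(\mu)=\big(U(b)+Z_\mu(b)\big)/A .
\]

\begin{lemma}\label{amp}
There is $C_1\ge2R+8$ such that the following holds for large $A$. Let $b-a=G/V$ and $\phi\in\R$. Suppose that on $[a,b]$
\[
|W|\le K,\qquad\big|U(t)-Ae^{i\phi}U_*(V(t-b))\big|\le AG^{-2}.
\]
Put $z_0=Ae^{i\phi}Z_*(-G)$ and $E(t)=e^{\lambda V(t-b)}$. Then $|z_0|\le C_1AE(a)$, every $\cR_\mu$ is $(C_1,E,a)$-bounded on $[a,b]$, and
\begin{equation}\label{curve}
\|p\|_{C^{1,\vartheta}[0,1]}\le C_1,\qquad|p(0)|\le2,\qquad|p(1)|\ge R+2 .
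\end{equation}
\end{lemma}

\begin{proof}
Divide $U$, $W$ and $Z_\mu$ by $Ae^{i\phi}$ and use the time $r=V(t-b)\in[-G,0]$. Equation \eqref{ray} keeps its form. Now $|U-U_*|\le G^{-2}$, $|W|\le G^{-2}$ and $|Z_\mu(-G)|\le Ce^{-\lambda G}$. As long as $|Z_\mu|\le1/4$, the inequality preceding \eqref{univ} gives
\[
|Z_\mu|'\le(\lambda+CG^{-2}+C|Z_\mu|)|Z_\mu| .
\]
By continuity, $|Z_\mu|\le Ce^{\lambda r}\le1/4$ on $[-G,-r_0]$ for a fixed large $r_0$. On this interval,
\[
|Z_1-Z_*|'\le(\lambda+CG^{-2}+Ce^{\lambda r})|Z_1-Z_*|+CG^{-2}e^{\lambda r},
\]
and hence $|Z_1-Z_*|\le CG^{-1}e^{\lambda r}$.

On the fixed interval $[-r_0,0]$, the solutions of \eqref{model} that start in the unit disc are uniformly bounded. Continuous dependence on the equation shows that $|Z_\mu|\le C$ there, and that $Z_1(0)\to Z_*(0)$ as $A\to\infty$. With \eqref{gain}, this gives the bounds on $|p(0)|$ and $|p(1)|$.

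We now know that $N^{q/2}\le1+CG^{-2}+Ce^{\lambda r}$ along every curve $(U+Z_\mu,W)$. By \eqref{univ}, $\|\cR_\mu(r,r')\|\le Ce^{\lambda(r-r')}$ for $r'\le r$. Thus $\partial_\mu Z_\mu(r)=\cR_\mu(r,-G)Z_*(-G)$ is $O(e^{\lambda r})$. Finally, Duhamel's formula and \eqref{holder} yield
\[
|p'(\mu)-p'(\tilde\mu)|\le C\int_{-G}^0e^{-\lambda r}\big(e^{\lambda r}|\mu-\tilde\mu|\big)^\vartheta e^{\lambda r}\,dr\le C|\mu-\tilde\mu|^\vartheta .\qedhere
\]
\end{proof}

\subsection{The cascade}

We fix $C_1$ as in Lemma \ref{amp}. The following definition is our induction hypothesis.

\begin{definition}
A pair $(\psi,\gamma)$ with trace $(U,W)$ is \emph{$A$-admissible} if $b=T-L/V\ge0$ and the following conditions hold.
\begin{itemize}
\item[$(A_1)$] The pair is $\Lambda$-regular, $|m|\le\Lambda$, $|\psi|\ge1/4$ everywhere, and $|W|\ge\frac12+\frac1A$ on $[0,T]$.
\item[$(A_2)$] On $[b,T]$ we have $\frac d{dt}(U-P)=F(U,W)+f$, with $|P|,|W|,|f|\le K-\frac1A$.
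\item[$(A_3)$] There are $a\in[0,b]$, $z_0\in\C$ and a continuous $E:[0,b]\to(0,1]$ with $E(b)=1$, such that $|z_0|\le\Lambda^{1/2}E(a)$, every $\cR_\mu$ is $(\Lambda^{1/2},E,a)$-bounded on $[0,b]$, and \eqref{curve} holds.
\item[$(A_4)$] $\cR_0$ is $(\Lambda,H,b)$-bounded on $[0,b]$, for a continuous nonincreasing $H>0$ with $H(0)\le e^{4\lambda G}H(b)$.
\end{itemize}
We extend $E$ by $1$ to $[b,T]$.
\end{definition}

\begin{proposition}\label{step}
Let $(\psi,\gamma)$ be $A$-admissible with $A$ large. Then Proposition \ref{layer}, applied with the above $a$ and $E$ and a suitable $g$, produces an $A_+$-admissible pair $(\psi+\varphi,\gamma_+)$, where $A_+/A\in[R,R+1]$. Moreover,
\begin{gather}
a_+=b_+-G_+/V_+\ge b+L/(2V),\qquad E_+\le e^{-\lambda G_+/2}\ \text{ on }[0,a_+],\label{out1}\\
|U_+|\ge A_+/2\ \text{ on }[a_+,b_+],\qquad|U_+-U|\le\Lambda^{-1}\ \text{ on }[0,b].\label{out2}
\end{gather}
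\end{proposition}

\begin{proof}
\textbf{The profile.} Each function $v_\mu=U+Z_\mu$ satisfies the equation in $(A_2)$ with the same $P$ and $f$. So Lemma \ref{free} applies to it. In particular, every $\cR_\mu$ is $(\Lambda,E,a)$-bounded on $[0,T]$.

By \eqref{curve}, there is an interval on which $|p|$ passes from $R$ to $R+1$ and stays between these values. The mean value theorem gives $\mu_1$ with
\[
R\le|p(\mu_1)|\le R+1,\qquad|p|'(\mu_1)\ge1 .
\]
Its distance from $0$ and from $1$ is at least $1/C_1$. Put $A_+=|p(\mu_1)|A$ and $\varpi=|p|^q$. Then $V_+=\varpi(\mu_1)V$ and $\varpi'(\mu_1)\ge1/C$. Define
\[
b_+=T-\frac{L_+}{V_+},\qquad a_+=b_+-\frac{G_+}{V_+},\qquad D=V(b_+-b),\qquad r=V_+(t-b_+).
\]
By \eqref{next}, $3L/4\le D\le L$ and $a_+-1/V_+\ge b+L/(2V)$.

Let $\eta:\R\to[0,1]$ be smooth, with $\eta=0$ on $(-\infty,-1]$ and $\eta=1$ on $[0,\infty)$. Set
\[
\chi(t)=\eta(r+G_+)\Big(\mu_1+\frac{\Phi(r)-r}{D\varpi'(\mu_1)}\Big),\qquad g(\zeta)=\chi(\zeta-1)z_0 .
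\]
For $r\ge-G_+-1$ the fraction is $O(G/L)$, and for $r\ge0$ it vanishes. Thus $0\le\chi\le1$ and $\|g\|_{C^2}\le CV^2|z_0|\le\Lambda E(a)$, so Proposition \ref{layer} applies.

Write $\hat U(t)=v_{\chi(t)}(t)$. The new trace satisfies
\begin{equation}\label{err}
\|(U_+,W_+)-(\hat U,W)\|_{C^1}\le\Lambda^{-q-5}.
\end{equation}
Since $1/2\le|(\hat U,W)|\le2\Lambda$, the values of $F$ and of $DF$ along these two curves differ by at most $\Lambda^{-4}$.

\medskip
\textbf{Conditions $(A_1)$ and $(A_2)$.} The first follows from Proposition \ref{layer}, \eqref{next} and \eqref{err}. On $[b_+,T]$ we have $\hat U=v_{\mu_1}$, so \eqref{err} gives $(A_2)$ with the same $P$. On $[0,a_+-1/V_+]$ we have $\hat U=U$, which gives the second bound in \eqref{out2}.

\medskip
\textbf{The new phase.} Let $t\in[a_+,b_+]$. Then $V(t-b)=D+r/\varpi(\mu_1)$, and Taylor's formula gives
\[
\varpi(\chi(t))\,V(t-b)=\varpi(\mu_1)D+\Phi(r)+O\big(L(G/L)^{1+\vartheta}+G^2/L\big).
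\]
Since $L^\vartheta=G^5$, the error is $O(G^{-3})$. Also $L^2/A\le G^{-3}$ and $p(\chi(t))=p(\mu_1)+O(G^{-3})$. Lemma \ref{free} and \eqref{err} therefore give
\[
U_+(t)=Ap(\mu_1)e^{i\varpi(\mu_1)D}\big(U_*(r)+O(G^{-3})\big).
\]
This proves the first bound in \eqref{out2}. As $G^{-3}=o(G_+^{-2})$, the new trace satisfies the assumptions of Lemma \ref{amp} with amplitude $A_+$. That lemma defines the seed $z_{0,+}$ and the weight $E_+$ on $[a_+,b_+]$. It also gives the part of $(A_3)$ that concerns this interval.

\medskip
\textbf{Earlier times.} Extend $H$ by the constant $H(b)$ to $[b,a_+]$. We estimate the backward propagator along $(\hat U,W)$ on three intervals:
\begin{itemize}
\item on $[0,b]$, by $(A_4)$;
\item on $[b,a_+-1/V_+]$, by Lemma \ref{free};
\item on $[a_+-1/V_+,a_+]$, by \eqref{univ}.
\end{itemize}
It is thus $(CL\Lambda,H,a_+)$-bounded. By \eqref{err} and Lemma \ref{pert}, the propagator along $(U_+,W_+)$ is $(\Lambda^2,H,a_+)$-bounded on $[0,a_+]$.

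On $[0,a_+]$ put $E_+=e^{-\lambda G_+}H/H(b)$. Then $E_+$ is continuous at $a_+$, and on this interval
\[
E_+\le e^{-\lambda G_++4\lambda G}\le e^{-\lambda G_+/2}.
\]
This proves \eqref{out1}. Solve the new ray equation backwards from the value $\mu z_{0,+}$ at $a_+$. By Lemma \ref{pert} and continuity, the solution is bounded by $2\Lambda^2C_1A_+E_+(t)$, which is smaller than any fixed negative power of $\Lambda$. Its propagator is therefore $(2\Lambda^2,E_+,a_+)$-bounded. Since $2\Lambda^2\le\Lambda_+^{1/2}$, this completes $(A_3)$.

Finally, let $H_+=H$ on $[0,a_+]$ and $H_+(t)=H(b)e^{-\lambda V_+(t-a_+)}$ on $[a_+,b_+]$. On the latter interval $N^{q/2}\le V_+(1+CG^{-2})$ along the trace. By \eqref{univ}, the new $\cR_0$ is $(C\Lambda^2,H_+,b_+)$-bounded. Since $H_+(0)/H_+(b_+)\le e^{4\lambda G+\lambda G_+}\le e^{4\lambda G_+}$, condition $(A_4)$ follows.
\end{proof}

\begin{proposition}\label{limit}
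Let $(\psi_0,\gamma_0)$ be $A_0$-admissible with $A_0$ large. Define $\psi_{n+1}=\psi_n+\varphi_n$ by iterating Proposition \ref{step}. Then $\psi_n$ converges in $C^\infty_{\rm loc}([0,T)\times\R^2)$ to a function $\psi$ with $|\psi|\ge1/4$, and $\gamma_n$ converges to a ray $\gamma_*$. The limit solves \eqref{planar} in $\{|x-\gamma_*(T)|\le T-t\}$, and
\begin{equation}\label{div}
\int_0^T|\psi(t,\gamma_*(t))|^q\,dt=\infty .
\end{equation}
Furthermore, $\sum_{n\ge1}\|\varphi_n(0)\|_{C^k}\le C_k\Lambda_0^{-1}$ for every $k$.
\end{proposition}

\begin{proof}
We have $a_n\to T$. If $t+\Lambda_n^{-1}\le a_n$ and $n\ge1$, then \eqref{out1} and Proposition \ref{layer}(iii) give
\[
|\partial^k\varphi_n(t,x)|\le C_k\exp\big(2M(k+1)\sqrt{G_n}-\lambda G_n/2\big)\le C_k\Lambda_n^{-1}.
\]
This proves the convergence. At $t=0$ the bound holds for all $n\ge1$, because $a_n\ge L_0/(2V_0)$. This gives the last assertion.

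The cones $\cK(\gamma_n,\Lambda_n)$ are nested, and the displacements and rotation angles of the rays are summable. Hence $\gamma_n\to\gamma_*$, and the limiting cone lies in every $\cK(\gamma_n,\Lambda_n)$. So $\psi$ solves \eqref{planar} there.

By \eqref{out2}, $|U_j|\ge A_n/4$ on $[a_n,b_n]$ for all $j\ge n\ge1$. Letting $j\to\infty$, we find that the integral in \eqref{div} is at least $4^{-q}G_n$ for every $n$.
\end{proof}

\subsection{Proofs of the main theorems}

Write $x=(x',x'')\in\R^2\times\R^{d-2}$ and $x_*=(\gamma_*(T),0)$. The limit in Proposition \ref{limit}, regarded as independent of $x''$, solves \eqref{NDE} in the $d$-dimensional cone with vertex $(T,x_*)$. Thus every $C_c^\infty$ function that equals $\psi(0,x')$ on the ball $\{|x-x_*|\le T\}$ is a blow-up datum. Below, $\xi$ denotes a smooth function equal to one on the unit ball and supported in the ball of radius two.

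\medskip
\noindent[\textbf{Proof of Theorem \ref{thm1}}]
Take $A$ large and $T=L/V$, so that $b=0$. Start from the exact solution and the ray
\[
\psi_0=e^{i(2^{q/2}-m)t}(1,i),\qquad\gamma_0(t)=(t,0).
\]
This pair is $A$-admissible, with $P=U$, $a=0$, $E=H=1$ and $z_0=(R+3)A$. Apply Proposition \ref{limit}, put $\delta=\Lambda^{-M}$, and define
\[
\Psi(x)=\xi\Big(\frac x{3T}\Big)\Big(\psi_0(0)+\sum_{n\ge1}\varphi_n(0,x')\Big)+\xi\Big(\frac{x''}{3\sqrt\delta}\Big)\varphi_0(0,x').
\]
The base of the cone lies in $\{|x|\le3T\}$, and the first coordinate of $x_*$ is at least $T-3\delta$. On the support of $\varphi_0(0)$ we have $x_1\le0$, and points of the base with $x_1\le0$ satisfy $|x''|^2\le6\delta$. So the cutoffs do not change the data on the base, and $\Psi$ is a blow-up datum with time $T$.

Fix an integer $k\ge\sigma$. The first term of $\Psi$ has $H^\sigma$ norm at most $C(T^{d/2-\sigma}+T^{-k}\Lambda^{-1})$. The second is supported in a set of measure $O(\delta^{(d+1)/2})$. By Proposition \ref{layer}(iii) and interpolation, its $H^\sigma$ norm is at most
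\[
C\Lambda^{M_0(k+1)}\delta^{(d+1)/4-\sigma}.
\]
We choose $M$ at the outset so that $M((d+1)/4-\sigma)>M_0(k+1)$. Note also that $\sigma<d/2$. As $A\to\infty$, both $T$ and $\|\Psi\|_{H^\sigma}$ then tend to zero, and the support of $\Psi$ shrinks to the origin. These facts remain true after we restore $c$.

Since $\sigma<d/2$, we can approximate $u$ in $H^\sigma$ by a normalized $\tilde u\in C_c^\infty(\R^d\setminus\{0\})$. For large $A$ the supports of $\Psi$ and $\tilde u$ are disjoint. Then
\begin{equation}\label{normal}
\psi^0=\Psi+\big(1-\|\Psi\|_{L^2}^2\big)^{1/2}\tilde u
\end{equation}
is a normalized blow-up datum, and it tends to $\tilde u$ as $A\to\infty$. \qed

\medskip
In this proof the first layer is not small in high norms. For Theorem \ref{thm2} we must amplify it as well. When the mass is large, a superposition of particle and antiparticle waves does this. The following lemma is proved in the Appendix.

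\begin{lemma}\label{base}
Let $|m|$ be large and define $A$ by $G=(\log|m|)^4$. There are $T\le1$ and an $A$-admissible pair $(\psi_0,\gamma_0)$, with $\gamma_0(t)=(t,0)$, such that
\[
E\le2e^{-\lambda G}\ \text{ on }[0,\Lambda^{-1}],\qquad\|\psi_0(0)\|_{C^k}\le A^{C(k+1)}\ \text{ for all }k .
\]
\end{lemma}

\noindent[\textbf{Proof of Theorem \ref{thm2}}]
Let $\ell\ge1$ and let $\tilde\Psi$ be a blow-up datum for the mass $\ell m$. By scaling, $\Psi(x)=\ell^{-1/q}\tilde\Psi(x/\ell)$ is a blow-up datum for the mass $m$, and
\[
\|\Psi\|_{H^k}\le\ell^{d/2-1/q}\|\tilde\Psi\|_{H^k}.
\]
The exponent of $\ell$ is negative because $q<2/d$.

If $m=0$, fix $\tilde\Psi$ from Theorem \ref{thm1} and let $\ell\to\infty$. If $m\neq0$, apply Lemma \ref{base} and Proposition \ref{limit} with the mass $\ell m$, and take $\tilde\Psi(x)=\xi(x/3)\psi(0,x')$. By Proposition \ref{layer}(iii), $\varphi_0(0)$ is now also small in $C^k$. Hence $\|\tilde\Psi\|_{H^k}$ is bounded by a power of $\log\ell$. In both cases $\|\Psi\|_{H^k}\to0$, which proves the first assertion.

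For the second, approximate $u$ in $H^k$ by a normalized $\tilde u\in C_c^\infty$. Translate $\Psi$ away from the support of $\tilde u$ and use \eqref{normal}. \qed

\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{base}]
As $|m|\to\infty$, the number $|m|$ dominates every power of $A$, and $\Lambda$ dominates every power of $|m|$. We look for a solution that depends only on $t$ and $x=x_1\in\R/2\pi\mathbb Z$. Then \eqref{planar} reads
\[
\partial_t\psi=-\sigma_3\partial_x\psi+mJ\psi+\mathcal N(\psi),\qquad J(v,w)=(-w,v),\quad\mathcal N(\psi)=i|\psi|^q\psi .
\]

\textbf{An approximate solution.} Put
\[
B=A^2,\qquad\Omega=(5B^2)^{q/2},\qquad\nu=\frac{3q\Omega}{20},\qquad b=\frac{\lambda G}\nu,\qquad T=b+\frac LV ,
\]
and let $\kappa$ be an integer nearest to $q\Omega/4$. Choose a periodic function with values in $[1,B]$ and Lipschitz constant at most $B\Omega$, equal to $B$ on $[0,b-1/\Omega]$ and to $1$ on $[b,1]$. Let $\varrho$ be a Fej\'er mean of degree at most $A^C$ that approximates it uniformly within $1/A$. Then $1\le\varrho\le B$. The function
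\[
\phi_0(t,x)=\varrho(x)\exp\big(i\kappa x+it(5\varrho(x)^2)^{q/2}\big)\,(2,-i)
\]
solves $\partial_t\phi_0=\mathcal N(\phi_0)$.

Let $\mathcal H_\rho$ be the space of periodic $\R^4$-valued functions with squared norm $\sum_j(1+j^2)e^{2\rho|j|}|\hat f_j|^2$. Its scalar version is a Banach algebra. By Bernstein's inequality, we can choose $\rho=A^{-C}$ so that $\phi_0(t,\cdot)$ extends to the strip of half-width $3\rho$ and stays within $1/100$ of its values on the real axis. Hence $\|\phi_0(t)\|_{\mathcal H_{2\rho}}\le A^C$. By Taylor expansion, $\mathcal N$ and its first two differentials are bounded by $A^C$ on a ball of fixed radius about $\phi_0(t)$, both in $\mathcal H_{2\rho}$ and in $\mathcal H_\rho$. The flow of $\mathcal N$ is $\phi\mapsto e^{it|\phi|^q}\phi$. Its linearization along $\phi_0$ is therefore a multiplication operator of norm at most $A^C$ on $\mathcal H_{2\rho}$.

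\medskip
\textbf{The exact solution.} We combine a Galerkin truncation with averaging, as in \cite{MS}. Let $\Pi$ be the projection onto the frequencies $|j|\le|m|^{1/4}$, and solve
\[
\partial_t\phi=\mathcal N(\phi)+S(t)\phi,\qquad S(t)=-\sigma_3e^{2mtJ}\partial_x\Pi,\qquad\phi(0)=\phi_0(0).
\]
We have $\|S\|\le|m|^{1/4}$, and $Q(t)=\int_0^tS$ satisfies $\|Q\|\le|m|^{-3/4}$. The function $\tilde\phi=(1-Q)\phi$ obeys
\[
\partial_t\tilde\phi=\mathcal N(\phi)-Q\big(\mathcal N(\phi)+S\phi\big)=\mathcal N(\tilde\phi)+O(A^C|m|^{-1/2}).
\]
Duhamel's formula for the linearization along $\phi_0$, with a continuity argument, gives $\|\phi-\phi_0\|_{\mathcal H_{2\rho}}\le A^C|m|^{-1/2}$ on $[0,T]$.

The function $e^{mtJ}\phi$ solves the full equation with an error of size at most $A^C\exp(-\rho|m|^{1/4}/2)$ in $\mathcal H_\rho$. The linear Dirac group is unitary on $\mathcal H_\rho$, and
\[
\exp\big(A^C-\rho|m|^{1/4}/2\big)\le|m|^{-1}.
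\]
By Gronwall's inequality, the exact solution $\psi_0$ with datum $\phi_0(0)$ exists on $[0,T]$ and satisfies
\[
\|\psi_0-e^{mtJ}\phi_0\|_{\mathcal H_\rho}\le|m|^{-1/3}.
\]
By the Cauchy--Kovalevskaya theorem and uniqueness, $\psi_0$ is holomorphic in $(t,x)$, with bound $A^C$, on balls of radius $(|m|A^C)^{-1}\ge\Lambda^{-1}$ about real points. The bounds on $\psi_0(0)$ follow from Bernstein's inequality.

\medskip
\textbf{Admissibility.} Observe that
\[
e^{\theta J}(2,-i)=(2\cos\theta+i\sin\theta,\ 2\sin\theta-i\cos\theta),
\]
and the second component has modulus at least one. This gives $(A_1)$. On $[b,T]$ the trace has norm at most $5$, so $(A_2)$ holds with $P=U$. Condition $(A_4)$ holds with $H(t)=\exp(-\lambda\int_0^tN^{q/2})$, by \eqref{univ} and $\Omega b=10G/3$.

It remains to verify $(A_3)$ with $a=0$ and $E(t)=e^{\nu(t-b)}$. On $[0,b-1/\Omega]$,
\[
(U,W)=Be^{i(\kappa+\Omega)t}\big(e^{mtJ}(2,-i)+O(GA^{-3})\big).
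\]
In the linearized ray equation put $z=e^{i(\kappa+\Omega)t}(Y_1+iY_2)$. By \eqref{DF}, the matrix of the equation for $Y$ is the sum of three terms. The first is the mean
\[
\begin{pmatrix}0&q\Omega/4-q\Omega/10\\ 2q\Omega/5-q\Omega/4&0\end{pmatrix}=\begin{pmatrix}0&\nu\\ \nu&0\end{pmatrix}.
\]
The second is a periodic function of $mt$ with mean zero and size $O(\Omega)$. The third is a remainder $O(1+\Omega GA^{-3})$.

We remove the periodic term by a change of variables $1+O(\Omega/|m|)$, as above. The remaining perturbation has integral $o(1)$. By Lemma \ref{pert}, the solution operator for $Y$ is $e^{\nu(t-t')\sigma_1}+o(1)e^{\nu(t-t')}$. On $[b-1/\Omega,b]$, the propagator and its inverse are bounded, by \eqref{univ}. Therefore $\cR_0$ is $(C,E,0)$-bounded and $\|\cR_0(b,0)\|\ge e^{\nu b}/C$.

Choose $z_0$ with $|z_0|\le CAE(0)$ so that $p_0=\cR_0(b,0)z_0/A$ has modulus $R+3$. By \eqref{holder}, a perturbation $Z$ of size $O(A)$ changes $D_vF$ by $O(\Omega A^{-\vartheta})$. The integral of this change over $[0,b]$ is $O(GA^{-\vartheta})=o(1)$. Lemma \ref{pert} and continuity now give $|Z_\mu|\le CAE$, and show that $\cR_\mu-\cR_0$ is $(o(1),E,0)$-bounded.

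Since $p'(\mu)=\cR_\mu(b,0)z_0/A$, we obtain $p'=p_0+o(1)$. Comparing $\cR_\mu$ with $\cR_{\tilde\mu}$ in the same way gives
\[
|p'(\mu)-p'(\tilde\mu)|\le CGA^{-\vartheta}|\mu-\tilde\mu|^\vartheta .
\]
As $p(0)=O(1/A)$, this proves \eqref{curve} and hence $(A_3)$. Finally, $E\le e^{\nu/\Lambda-\lambda G}\le2e^{-\lambda G}$ on $[0,\Lambda^{-1}]$.
\end{proof}

\noindent\textbf{Future remark.} Several questions are left open.
\begin{itemize}
\item[(1)] We control the solution only inside one light cone, and do not exclude an earlier singularity outside it.
\item[(2)] The data are finely tuned, and we do not know whether blow-up is stable.
\item[(3)] Theorem \ref{thm2} does not cover the mass-critical power $s=2+2/d$.
\item[(4)] The Hartree term and the variable potentials of \cite{CDGW} are not treated here.
\end{itemize}

\end{document}
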